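\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newcommand{\nn}{{\bf n}}
\newcommand{\RR}{{\bf R}}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\TT}{{\bf T}}
\newcommand{\Sph}{{\bf S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Generic metrics without Morse index bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A closed two-sided minimal hypersurface $\Sigma\subset M$, with unit normal $\nn$ and second fundamental form $A$, has Jacobi operator $Lu=\Delta u+(|A|^2+\operatorname{Ric}(\nn,\nn))u$. Its {\it Morse index} is the largest dimension of a space of functions on which $Q(u)=-\int uLu$ is negative definite. It is {\it unstable} if the index is positive and {\it nondegenerate} if $L$ has no kernel. On a surface with curvature $K$, $\Sigma$ is a geodesic and $Lu=u''+Ku$. For noncompact geodesics the index is defined using compactly supported $u$.

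Colding and Hingston \cite{CH1} found on every closed orientable surface a metric with simple closed geodesics of unbounded index and with a geodesic lamination that has infinitely many unstable leaves. They left open whether such a metric can be bumpy, and suggested that a stronger generic hypothesis should restore an index bound. Our first result answers the question.

\begin{Thm}\label{t:KS}
Every conformal class on every $M^2$ contains a bumpy Kupka--Smale metric which has a geodesic lamination with infinitely many unstable leaves and, for each $k\geq 0$, infinitely many simple closed geodesics of Morse index exactly $k$.
\end{Thm}

Here {\it bumpy} means that all closed geodesics, iterates included, are nondegenerate. A noncompact simple geodesic has {\it closed ends} if its forward and backward limit sets are closed geodesics. Following \cite{CH2}, a bumpy metric is {\it Kupka--Smale} if no such geodesic has a bounded Jacobi field without zeros. It is shown in \cite{CH2} that for these metrics a geodesic lamination with closed ends has finitely many leaves, and that the index is bounded on any family of simple closed geodesics all of whose limits have closed ends. By Theorem \ref{t:KS}, on no surface can the hypothesis on the ends be dropped from either statement.

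Spaces of metrics carry the $C^\infty$ topology, and a set is {\it residual} if it contains a countable intersection of open dense sets. On the torus no generic hypothesis at all gives an index bound:

\begin{Thm}\label{t:torus}
For $n\geq1$, the flat metrics on $\TT^{n+1}$ have an open neighborhood $\cU$ with the following property. Each metric in a residual subset of $\cU$ has, for each $k\geq1$, infinitely many embedded minimal $n$-tori with $|A|<1$ and Morse index exactly $k$.
\end{Thm}

For $n=1$ these are simple closed geodesics. Colding and De Lellis \cite{CD} conjectured that, for a generic metric on a closed $3$-manifold, embedded minimal surfaces of fixed genus have bounded index provided their limits are smooth laminations. They also mention the corresponding conjecture for geodesics. As they note, a curvature bound forces the limits to be smooth laminations. So Theorem \ref{t:torus} disproves both conjectures.

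The interest in these bounds goes back to Pitts and Rubinstein \cite{PiRu}, who asked for a bound on the index of embedded minimal tori in $\Sph^3$ for a large class of metrics. If the curvature of the surfaces is allowed to blow up, such a bound fails on an open set of metrics on every $3$-manifold:

\begin{Thm}\label{t:open}
On every $M^3$ there is an open set $\cV$ of metrics, each of which has, for every ${\bf g}\geq0$, embedded orientable minimal surfaces of genus ${\bf g}$ and arbitrarily high Morse index. The set $\cV$ is $C^0$-dense, and it contains metrics of positive scalar curvature whenever $M$ carries one.
\end{Thm}

Individual metrics without index bounds were constructed for tori in \cite{CH1}, for spheres in \cite{HaNoRu}, and for each given genus in \cite{CD}. The closest result is due to Qiu and Yin \cite{QY}. They found an open set of metrics on ${\bf RP}^3$ whose lifts to $\Sph^3$ have antipodally invariant minimal spheres of unbounded index. Theorem \ref{t:open} needs no symmetry, holds on every $M^3$, and covers all genera at once, including tori. Our surfaces are stacks of sheets over a stable sphere, as in \cite{CD} and \cite{QY}. The way in which a Green function determines the sizes and positions of successive necks is as in \cite{QY}; cf.\ \cite{KaMc}. The proof below does not use results from these papers.

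Some open sets of metrics do have index bounds, for instance negatively curved metrics on surfaces. We do not know whether, on a surface other than the torus, the metrics without index bounds are residual in some nonempty open set.

Theorem \ref{t:torus} has the shortest proof, so it comes first, in Section \ref{s:torus}. Theorems \ref{t:KS} and \ref{t:open} are proved in Sections \ref{s:KS} and \ref{s:open}. Throughout, $M^2$ is a closed orientable surface and $M^3$ is a closed $3$-manifold.

\section{Index of leaves of minimal foliations}\label{s:torus}

We will use two conformal changes of the metric. Let $\Sigma^n$ be a two-sided hypersurface with mean curvature $H=\operatorname{div}\nn$, and let $b$ be a function on $\Sigma$. Suppose that $H$ and $b$ are supported in a compact piece of $\Sigma$ with a tubular neighborhood that meets no other sheet of $\Sigma$. Let $s$ be the signed distance and $\chi(s)$ a cutoff function for this neighborhood, equal to $1$ near $s=0$.

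\begin{Lem}\label{l:conf}
(1) $\Sigma$ is minimal in the metric $e^{-2Hs\chi/n}g$.

(2) If $\Sigma$ is minimal for $g$, then it is minimal for $e^{-bs^2\chi/n}g$. The induced metric and $A$ are unchanged, and $L$ becomes $L+b$.
\end{Lem}

\begin{proof}
The area element of a small normal graph is multiplied by $e^{-Hs}$ in (1) and by $e^{-bs^2/2}$ in (2).
\end{proof}

By the implicit function theorem, a nondegenerate closed embedded minimal hypersurface persists, with the same index, under small changes of the metric.

We also need Moser's stability theorem, applied to the area of graphs with a fixed Diophantine slope.

\begin{Thm}[\cite{Mo}]\label{t:moser}
Let $g_0$ be a constant metric on $\RR^{n+1}/\ZZ^{n+1}$ and let $\delta>0$. Every metric sufficiently $C^\infty$-close to $g_0$ has a minimal foliation which is the image of a linear foliation under a smooth diffeomorphism $\delta$-close to the identity in $C^2$.
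\end{Thm}

\begin{proof}[Proof of Theorem \ref{t:torus}]
Choose $\cU$ so that each of its metrics has a foliation as in Theorem \ref{t:moser} with $|A|<1$. Fix $k\geq1$ and $i$. The metrics having a nondegenerate embedded minimal torus with index $k$, area $>i$ and $|A|<1$ form an open set. It is enough to show that this set is dense in $\cU$.

Let $g\in\cU$. After a diffeomorphism, its minimal foliation is $\ker\eta$ for a constant $1$-form $\eta$. Write $g=g^\top+f^2\eta^2$, where $f>0$ and the kernel of $g^\top$ is the normal line. For a $1$-form $\xi$ close to $\eta$ put
$$g_\xi=g^\top+f^2\xi^2 .$$
Contracting the volume form of $g_\xi$ with the unit normal of $\ker\xi$ gives the volume form of $g^\top$. This $n$-form does not depend on $\xi$, and it is closed because the leaves of $\ker\eta$ are minimal. Hence, whenever $\ker\xi$ is integrable, its leaves are minimal for $g_\xi$. This is the usual calibration argument.

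Approximate $\eta$ by a multiple of an integral form. In suitable coordinates $(x_1,\dots,x_n,y)\in\RR^{n+1}/\ZZ^{n+1}$ this form is $\lambda\,dy$. Fix a small $\eps>0$, and for $0\leq\mu\leq1$ set
$$\xi=\lambda\,(dy-a(y)\,dx_1),\qquad a(y)=\eps\,(\sin^2\pi ky+\mu).$$
The metrics $g_\xi$ are as close to $g$ as we like, uniformly in $\mu$. The leaves have $|A|<1$ and are the graphs $y=Y(x_1)$ with $Y'=a(Y)$. For $\mu>0$, $Y$ increases by $1/k$ in time
$$T=\big(k\eps\sqrt{\mu(1+\mu)}\,\big)^{-1}.$$
Let $\mu\to0$ through values for which $T$ is an integer. The leaf $\Sigma$ with $Y(0)=1/(2k)$ is then an embedded torus, parameterized by $x\in(\RR/kT\ZZ)\times\TT^{n-1}$, and its area tends to infinity. Translating it in $x_1$ gives other leaves. So $J=f\,a(Y)$ is a positive Jacobi field, and
$$Q(Jv)=\int_\Sigma J^2|\nabla v|^2 .$$

For $0\leq j<k$, let $D_j\subset\Sigma$ be the disk $|x-(jT,0,\dots,0)|\leq1/4$. At its center $y=(j+\frac12)/k$ and $a\geq\eps$. Thus $D_j$ converges smoothly as $\mu\to0$, and it has a neighborhood of fixed size that meets no other sheet of $\Sigma$. Let $b_j\geq0$ be a fixed bump function on $D_j$. By the Poincar\'e inequality there is $C$, independent of $\mu$, such that
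\begin{equation}\label{e:poinc}
\int b_jJ^2v^2\leq C\int_{D_j}J^2|\nabla v|^2\qquad\text{whenever }\int b_jJ^2v=0 .
\end{equation}
Fix a small $\kappa\in(0,1/C)$ and apply Lemma \ref{l:conf}(2) with $b=\kappa\sum b_j$. Each $C^r$ norm of this change of metric is $O(\kappa)$, uniformly in $\mu$. The new second variation is
$$Q'(Jv)=\int J^2|\nabla v|^2-\kappa\sum_j\int b_jJ^2v^2 .$$
By \eqref{e:poinc}, $Q'$ is positive definite on a subspace of codimension $k$.

Let $v_j(x_1)$ be $1$ for $|x_1-jT|\leq T/2-1$, $0$ for $|x_1-jT|\geq T/2$, and linear in between. By symmetry $kY(jT\pm T/2)\in\ZZ$, so $J=O(\mu)$ where $\nabla v_j\neq0$. Hence $Q'(Jv_j)<0$ for small $\mu$. The $v_j$ have disjoint supports up to measure zero. Therefore $\Sigma$ is nondegenerate of index $k$.
\end{proof}

\section{Kupka--Smale metrics without Morse index bounds}\label{s:KS}

As in \cite{CH1}, the index will come from a one-parameter family of noncompact geodesics, each of which can be made unstable by an arbitrarily small perturbation. The difference is that our geodesics limit on a lamination without closed leaves. Their degeneracy is then compatible with the Kupka--Smale condition.

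\medskip
{\sc The arcs.} Let $S$ be a hyperbolic sphere with four holes and geodesic boundary, and let $\sigma$ be a boundary component. Let $\psi$ be a pseudo-Anosov map of $S$ preserving each boundary component. It has a measured geodesic lamination $(\cL,\nu)$ with $\psi_*\nu=\lambda\nu$, $\lambda>1$. This lamination is minimal, has no closed leaves, and crosses every essential arc. The component of $S\setminus\cL$ containing $\sigma$ is a crown, that is, an annulus whose other side consists of leaves of $\cL$ forming spikes; see \cite{CB}, \cite{FLP}.

Take an essential simple arc $\alpha$ with both ends on $\sigma$. Let $\alpha_n$ be the simple geodesic arc orthogonal to $\sigma$ in the class of $\psi^n(\alpha)$. Then $\nu(\alpha_n)=\lambda^{-n}\nu(\alpha_0)>0$, so the $\alpha_n$ are distinct and their lengths tend to infinity. Pass to a subsequence along which $\alpha_n$ has a Hausdorff limit $\Lambda$ and its two ends converge to rays orthogonal to $\sigma$. Since $\nu(\alpha_n)\to0$, these rays do not cross $\cL$. Each therefore runs out a spike of the crown and has limit set $\cL$. In particular $\cL\subset\Lambda$.

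Fix a lift $\tilde\sigma$ of $\sigma$ to the universal cover $\tilde S\subset{\bf H}^2$. Lift the two ends of $\alpha_n$ so that they start at points $p_n<p_n'<p_n+|\sigma|$ of $\tilde\sigma$. We may assume that these lifts converge to rays with ideal endpoints $\xi$ and $\xi'$. Choose disjoint intervals $I<I'$ inside one period of $\tilde\sigma$. For $x\in I$, respectively $x\in I'$, let $\rho_x$ be the projection to $S$ of the ray from $x$ to $\xi$, respectively $\xi'$. The lifted crown is convex, so $\rho_x$ lies in the crown. Its limit set is $\cL$.

\begin{Lem}\label{l:arcs}
Let $x_1<\dots<x_m$ lie in $I$ and $x_{m+1}<\dots<x_{2m}$ in $I'$. For each $n$ there are disjoint simple geodesic arcs $\beta_{n,i}\subset S$, $1\leq i\leq m$, from $x_i$ to $x_{2m+1-i}$, with the following properties. As $n\to\infty$ their ends converge smoothly on compact sets to the rays $\rho_{x_i}$, $1\le i\le 2m$. Any neighborhood of $\Lambda\cup\bigcup\rho_{x_i}$ contains these arcs for large $n$.
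\end{Lem}

\begin{proof}
Take $m$ parallel copies of $\alpha_n$. Slide their endpoints along $\sigma$ to the $x_i$, preserving their order and moving each a bounded distance. Let $\beta_{n,i}$ be the geodesic arcs homotopic, with fixed endpoints, to the resulting disjoint simple arcs. Their lifts are chords of the convex set $\tilde S$ with pairwise unlinked endpoints. So the $\beta_{n,i}$ are simple and disjoint.

The endpoints of a lift of $\beta_{n,i}$ are within bounded distance of those of a lift of $\alpha_n$. This gives the convergence of the ends. It also shows that points of $\beta_{n,i}$ at distance at least $t$ from both ends lie within $Ce^{-t}$ of $\alpha_n$, which gives the last claim.
\end{proof}

It follows that the rays $\rho_x$ are simple and pairwise disjoint.

\medskip
{\sc The metric.} Cap off $\sigma$ by a disk $D$. Choose disjoint intervals $I_1<I_2<I_3$ in $I$ and $I_4<I_5<I_6$ in $I'$. Join $I_1$ to $I_2$, $I_4$ to $I_5$, and $I_3$ to $I_6$ by three disjoint bands in $D$.

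Along the rays from $I$, or from $I'$, the hyperbolic metric is $dt^2+e^{-2t}dy^2$, where $y$ labels the rays and $-t$ is a Busemann function. Extend the hyperbolic metric slightly across $\sigma$. Then extend it over each band in the form $dt^2+f(t,y)^2dy^2$ with $f>0$, replacing $t$ by a constant minus $t$ at one end of the band. Extend it arbitrarily over the rest of $D$. The surface $S\cup D$ is planar, so it embeds conformally in a coordinate disk of $M$. Its metric thus extends to a metric $g_0$ in the given conformal class.

Each curve $y=\text{const}$ in a band continues along two rays to a complete simple geodesic, which we call a {\it band leaf}. Band leaves are pairwise disjoint and have limit set $\cL$ at both ends. Along a band leaf, $K=-1$ outside $D$, and $f$ extends to a positive Jacobi field that decays exponentially at both ends. Hence $0$ is the lowest eigenvalue of $-L$ on $L^2(\RR)$, and it is simple and isolated. So if $b\geq0$ is a bump function on the part of the leaf in $D$ and $\kappa\neq0$ is small, then
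\begin{equation}\label{e:kappa}
L+\kappa b\text{ is invertible, of index $1$ if $\kappa>0$ and of index $0$ if $\kappa<0$.}
\end{equation}

Choose a {\it central} leaf in the interior of each band. In the third band also choose a strictly monotone sequence of leaves $\ell_j\to\ell_\infty$, away from the central one. Make every $\ell_j$ unstable by Lemma \ref{l:conf}(2) and \eqref{e:kappa}. Use disjoint supports inside $D$, away from the central leaves, and let $\kappa_j\to0$ so fast that the resulting metric $g_1$ is smooth. Then
$$\cL_1=\cL\cup\ell_\infty\cup\bigcup_j\ell_j$$
is a geodesic lamination for $g_1$ with infinitely many unstable leaves.

Let $Z$ be the union of $\Lambda$, $\cL_1$ and the central leaves. It is closed. Put $O=M\setminus Z$, and let $X$ be the closure of $C_c^\infty(O)$ in $C^\infty(M)$. We identify $\phi\in X$ with the metric $e^{2\phi}g_1$. These metrics agree with $g_1$ to infinite order along $Z$. For all of them, therefore, $\cL_1$ is a geodesic lamination with infinitely many unstable leaves.

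\begin{Lem}\label{l:KSres}
The bumpy Kupka--Smale metrics are residual in $X$.
\end{Lem}

\begin{proof}
Let $\gamma\subset Z$ be a complete geodesic. If $\gamma$ is one of the countably many band leaves in $Z$, then it is not closed and does not have closed ends. Otherwise it meets those leaves in a countable set, so it lies in the closed set $\Lambda$. Then $K=-1$ along $\gamma$, and $\gamma$ has no nonzero bounded Jacobi field.

All other geodesics meet $O$, and Lemma \ref{l:local} applies to them. It gives bumpiness first. In a bumpy metric, the closed ends of a simple geodesic are hyperbolic and the geodesic spirals into them, by \cite{CH2}. So Lemma \ref{l:local} also gives the Kupka--Smale condition.
\end{proof}

\begin{Lem}\label{l:dense}
For all $k\geq0$ and $R>0$, an open dense set of metrics in $X$ have a nondegenerate simple closed geodesic of index $k$ and length $>R$.
\end{Lem}

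\begin{proof}
Only density needs proof, and we may start from $g=e^{2\phi}g_1$ with $\phi\in C_c^\infty(O)$. Then $g=g_0$ on a neighborhood $U$ of $\Lambda$ and the central leaves.

Put $m=k+3$. Choose one noncentral leaf in each of the first two bands and $m-2$ in the third. Take them so close to the central leaves that they lie in $U$ and meet $Z$ only in $S$. They cross $\sigma$ at points $x_1<\dots<x_{2m}$ as in Lemma \ref{l:arcs}. Their arcs in $D$ join $x_1$ to $x_2$, and $x_i$ to $x_{2m+3-i}$ for $i\geq3$. By \eqref{e:kappa}, an arbitrarily small perturbation supported in $O\cap D$ makes the Jacobi operators of all $m$ leaves invertible, with index $1$ for $k$ of them and index $0$ for the rest. Call the perturbed metric $g'$.

For large $n$ the arcs $\beta_{n,i}$ lie in $U$, so they are geodesics for $g'$. The $m$ arcs in $D$ connect $\beta_{n,1}$ to $\beta_{n,2}$, and $\beta_{n,i}$ to $\beta_{n,i+2}$ for $i\leq m-2$. The union of all these arcs is therefore a single simple closed curve, with corners at the $x_i$.

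Prolong the $\beta_{n,i}$ into $D$ as geodesics. Over each of the $m$ arcs in $D$ we get two normal graphs, one from each end, and both tend to zero in $C^\infty$. Interpolate between them with a fixed cutoff function. This gives a smooth simple closed curve $\gamma_n$. Its geodesic curvature tends to zero in $C^\infty$ and is supported in a fixed compact subset of $O\cap D$, where the strands are uniformly separated. By Lemma \ref{l:conf}(1), $\gamma_n$ is a geodesic for metrics in $X$ that converge to $g'$. Its length tends to infinity.

It remains to find the index. Along $\gamma_n$ we have $K=-1$ on the arcs $\beta_{n,i}$, whose lengths tend to infinity. On the $m$ arcs in $D$, $K$ converges to the curvature along the chosen leaves. Transplanting compactly supported test functions from the $k$ unstable leaves shows that the index is at least $k$.

Conversely, choose $\chi_1,\dots,\chi_m$ on $\gamma_n$ with $\sum\chi_j^2=1$ and $\sup|\chi_j'|\to0$, where $\chi_j$ is supported in the $j$-th arc in $D$ and the two adjacent long arcs. Then
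$$Q(u)=\sum_jQ(\chi_ju)-\sum_j\int(\chi_j')^2u^2 .$$
Regard $\chi_ju$ as a function on the $j$-th leaf. This changes $Q(\chi_ju)$ by $o(1)\int u^2$. On that leaf, $Q(v)\geq\delta\int v^2$ for some $\delta>0$ on a subspace whose codimension is the index. So for large $n$, $Q$ is positive definite on a subspace of codimension at most $k$. Hence $\gamma_n$ is nondegenerate of index $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:KS}]
Since $X$ is a Fr\'echet space, the residual set in Lemma \ref{l:KSres} meets the intersection of the sets in Lemma \ref{l:dense} over all $k$ and all integers $R$.
\end{proof}

\section{Open sets of metrics without Morse index bounds}\label{s:open}

Let $\cV$ be the interior of the set of metrics on $M^3$ that have embedded orientable minimal surfaces of unbounded index in every genus.

Let $\bar g$ be a metric on $\Sigma=\Sph^2$, let $c\geq0$ be a function, not identically zero, and put $L_*=\Delta-c$. Call $c$ {\it admissible} if there are disjoint closed disks $D_1,D_2,D_3$, and closed disks $B_i$ in their interiors, such that every positive solution of $L_*u=0$ on $D_i$ has positive outward derivative along $\partial B_i$. This depends only on the conformal class of $\bar g$ and the form $c\,dA$.

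\begin{Lem}\label{l:adm}
For every $\bar g$ there are admissible $c$ with $\int c\,dA$ arbitrarily small.
\end{Lem}

\begin{proof}
Take conformal coordinates in which $D_i=\{|x|\leq1\}$, and a radial bump function $c_1\geq0$ on the unit disk with small integral. Put $B_i=\{|x|\leq\varrho\}$ and $c\,dA=\varrho^{-2}c_1(x/\varrho)\,dx$ on each $D_i$.

Suppose that this is not admissible for a sequence $\varrho\to0$. Rescaling and Harnack's inequality give a positive solution of $\Delta u=c_1u$ on $\RR^2$ with $\partial_ru\leq0$ somewhere on $|x|=1$. The positive radial solution $u_1$ has $\partial_ru_1>0$ there and grows logarithmically. By B\^ocher's theorem at infinity, $u-tu_1$ is bounded for some $t$. Its square is subharmonic, hence constant, and so $u=tu_1$. This is a contradiction.
\end{proof}

\begin{Pro}\label{p:stack}
Suppose that $(M^3,g_*)$ contains a collar $\Sigma\times(-\delta,\delta)$ on which $g_*=dz^2+e^{cz^2/2}\bar g$, with $c$ admissible. Then for small $h>0$ there are metrics $g_h\in\cV$ with $g_h\to g_*$ in $C^0$ and $\Scal(g_h)\geq\Scal(g_*)-O(h)$.
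\end{Pro}

We will use that
\begin{equation}\label{e:scal}
\Scal(dz^2+e^F\bar g)=2K(e^F\bar g)-2F_{zz}-\tfrac32F_z^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:open}]
In a thin collar of an embedded sphere, any metric is $C^0$-close to one as in Proposition \ref{p:stack}. So $\cV$ is $C^0$-dense.

For the last claim, there are functions $\beta(z)$ with arbitrarily small support, equal to $z^2/2$ near $0$, with $|\beta''|\leq C_1$ for a fixed $C_1$. Choose an admissible form $c\,dA$ with integral less than $4\pi/C_1$. Solving a Poisson equation gives a conformal metric $\bar g$ with $K\,dA>C_1c\,dA$. By \eqref{e:scal}, $dz^2+e^{c\beta}\bar g$ has $\Scal>0$ when the support of $\beta$ is small, and it is a product outside this support. Now $\bar g$ is joined to a round metric through conformal metrics with $K>0$. By \cite{GrLa} we can thus cap off both ends and take the connected sum with $M$, keeping $\Scal>0$. Then apply Proposition \ref{p:stack}.
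\end{proof}

The rest of this section proves Proposition \ref{p:stack}. We solve coupled equations on the necks and on the sheets, in the manner of the inner--outer gluing method; cf.\ \cite{dPKW}.

\medskip
{\sc The metrics.} Choose $\psi\geq0$, supported away from the $D_i$, so that the solution of $L_*u=-\psi$ satisfies $u>3$. Let $\Theta$ be smooth and convex, with $\Theta(t)=0$ for $t\leq1$ and $\Theta(t)=t-3/2$ for $t\geq2$. On $|z|\leq\delta/2$ set
$$g_h=dz^2+\exp\big(cz^2/2-h^2\psi\,\Theta(z/h)\big)\,\bar g,$$
and cut off the new term for larger $z$ with a fixed function of $z$. Then $g_h\to g_*$ in $C^0$. The scalar curvature bound follows from \eqref{e:scal} and $\Theta''\geq0$. Let $g_h'$ be given by the same formula with $t-3/2$ in place of $\Theta(t)$.

The sphere $\{z=0\}$ is totally geodesic and strictly stable for $g_h$. So for fixed $h$, every metric $g$ sufficiently close to $g_h$ has a minimal sphere nearby. Using Fermi coordinates for that sphere, we may assume that $\Sigma=\{z=0\}$ is minimal, $g=dz^2+g_z$, and $\|g-g_h\|_{C^{10}}\leq h^2$ on $|z|\le\delta/2$. We show that, if $h$ is small, every such $g$ has the required surfaces.

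The metrics $g^\flat=g+g_*-g_h$ and $g^\sharp=g+g_h'-g_h$ are within $O(h)$ of $g_*$ in $C^{10}$. Moreover,
\begin{equation}\label{e:agree}
g=g^\flat\text{ for }z\leq h,\qquad g=g^\sharp\text{ for }z\geq2h,\qquad g=g^\flat=g^\sharp\text{ over each }D_i .
\end{equation}
Let $\cM$ be the minimal graph operator of $g^\flat$, so that the first variation of area is $-\int_\Sigma\cM(U)\dot U$. Its linearization at $0$ is the Jacobi operator $L$ of $\Sigma$, which is $O(h^2)$-close to $L_*$. The operator $\cM^\sharp$ of $g^\sharp$ agrees with $\cM$ off the support of $\psi$. On that support,
\begin{equation}\label{e:sharp}
\cM^\sharp(U)=\cM(U)+h\psi+O(h^2)\qquad\text{if }U=O(h)\text{ in }C^{2,1/2}.
\end{equation}

Define $G$ and $u_0$ by $LG(\cdot,p)=-2\pi\delta_p$ and $Lu_0=-\psi$. For small $h$ we have $u_0>3$ and $G\geq1/C_0$. By admissibility and compactness, if $u=u_0$, or if $u=G(\cdot,p)$ with $p\in B_k$ and $k\neq i$, then
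\begin{equation}\label{e:out}
1/C_0\leq u\leq C_0\text{ and }|\nabla u|\leq C_0\text{ on }D_i,\qquad\partial_\nu u\geq1/C_0\text{ on }\partial B_i .
\end{equation}

\medskip
{\sc The sheets.} Fix $N$ and nonempty sets $S_1,\dots,S_N\subset\{1,2,3\}$ with $S_j\cap S_{j+1}=\emptyset$. There will be sheets numbered $0,\dots,N$ from the top down. For each $i\in S_j$, a neck $a=(j,i)$ over $D_i$ will join the sheets $j-1$ and $j$. The resulting surface has genus $\sum(|S_j|-1)$. Alternating $\{1\}$ with either $\{2\}$ or $\{2,3\}$ gives any prescribed genus for all large $N$.

On the cylinder $\RR\times\Sph^1$, with coordinates $(s,\vartheta)$, write
$$\rho=\cosh s,\qquad e=(\cos\vartheta,\sin\vartheta),\qquad\cJ=\partial_s^2+\partial_\vartheta^2+2\rho^{-2}.$$
Let $\|w\|_k$ be the supremum over $s$ of $\rho^{-1/2}\|w\|_{C^{k,1/2}([s-1,s+1]\times\Sph^1)}$. The unknowns are, for each neck $a=(j,i)$ and each sheet $j$,
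\begin{equation}\label{e:unknowns}
p_a\in B_i,\qquad\theta_a\in[1/\Gamma,\Gamma],\qquad\|w_a\|_2\leq\Gamma,\qquad\|v_j\|_{C^{2,1/2}(\Sigma)}\leq h^{1/10}.
\end{equation}
The constant $\Gamma$ is chosen first, and then $h$ is taken small. Constants written $C_0$ do not depend on $\Gamma$; others may. The notation $o(\cdot)$ refers to $h\to0$. All estimates are uniform in $N$, the $S_j$, the metric $g$ and the unknowns.

Starting from $\eps_0=h$, define for $a=(j,i)$
$$\tau_a=\theta_a\frac{\eps_{j-1}}{|\log\eps_{j-1}|},\qquad\eps_j=\sum_{i\in S_j}\tau_{(j,i)} .$$
Thus $\eps_j=o(\eps_{j-1})$. Put $\Phi_0=hu_0$, $\Phi_{N+1}=0$ and
$$\Phi_j=\sum_{i\in S_j}\tau_{(j,i)}G(\cdot,p_{(j,i)}),\qquad\varphi_j=\Phi_j-\Phi_{j+1}+\eps_jv_j .$$
Note that $\Phi_{j-1}/\eps_{j-1}$ satisfies \eqref{e:out} for each $i\in S_j$.

\medskip
{\sc The necks.} Fix $a=(j,i)$ and abbreviate $\tau=\tau_a$, $\eps=\eps_{j-1}$, $w=w_a$, $\varphi_+=\varphi_{j-1}$ and $\varphi_-=\varphi_j$. Then $\eps$ is comparable to $\tau|\log\tau|$. Let $x$ be normal coordinates on $\Sigma$ at $p_a$, chosen continuously in $p_a$, and put $r=|x|$ and $r_0=\tau^{1/10}$.

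Estimates near the neck are scale invariant. They refer to H\"older norms on bands of unit length in $(\log r,\vartheta)$ or $(s,\vartheta)$. The norm is $C^{2,1/2}$ for height functions, $C^{1,1/2}$ for their gradients, and $C^{0,1/2}$ for second order expressions.

Since $L(G(\cdot,p_a)+\log r)=O(|\log r|)$, the $W^{2,p}$ and Schauder estimates show that $G(\cdot,p_a)+\log r$ is an affine function plus $O(r^{3/2})$. Hence
$$\varphi_\pm=\pm\tau\log r+d_\pm+b_\pm\cdot x+R_\pm,\qquad R_\pm=O(\eps r^{3/2}),$$
where
\begin{equation}\label{e:db}
d_+=\Phi_{j-1}(p_a)+o(\eps),\quad b_+=\nabla\Phi_{j-1}(p_a)+o(\eps),\quad|d_-|+|b_-|=o(\eps).
\end{equation}
Put $m=(d_++d_-)/2$ and
$$\tilde\varphi_\pm=m\pm\tau\log(2r/\tau)+b_\pm\cdot x+R_\pm .$$
This differs from $\varphi_\pm$ by a constant of size $O(\eps)$. The constant vanishes if
\begin{equation}\label{e:match}
d_+-d_-=2\tau\log(2/\tau).
\end{equation}

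In the coordinates $(x/\tau,(z-m)/\tau)$ consider the catenoid $(\rho e,s)$, with Euclidean unit normal $(-e/\rho,\tanh s)$. Fix a smooth vector field $V$ along it with normal component $1$, equal to $(0,\coth s)$ for $|s|\geq1$. Fix a cutoff $\eta(s)$ that is $0$ for $|s|\leq1$ and $1$ for $|s|\geq2$. From now on $\pm$ is the sign of $s$, and $r=\tau\rho$. The {\it neck} is the surface $(\rho e,s)+WV$, for $r\leq2r_0$, where
$$W=W_1+\eta\,\tau^{-1}R_\pm(\tau\rho e)\tanh s+\eps w,\qquad W_1=\eta\,(b_\pm\cdot e)\sinh s .$$
For $|s|\geq2$ it consists of the graphs of $U_\pm=\tilde\varphi_\pm+\omega_\pm$, where
\begin{equation}\label{e:omega}
\omega_\pm=\tau\,(s\mp\log2\rho+\eps w\coth s)=O(\tau\rho^{-2}+\tau\eps\rho^{1/2}).
\end{equation}

Define $\cH$ by writing the first variation of the area of the neck, in the metric $\tau^{-2}g$, as $-\int\cH\,\dot W\,ds\,d\vartheta$. In the Euclidean metric, the linearization of $\cH$ at $W=0$ is $\cJ$. In the chart $x$ we multiply $\cM$ and $L$ by the area density of $\Sigma$ without changing notation. Then $\cH=\pm\tau\rho^2\cM(U_\pm)$ for $|s|\geq2$. Set
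$$E=\cH-\eps\cJ w\mp\eta\,\tau\rho^2L\tilde\varphi_\pm .$$

\begin{Lem}\label{l:error}
For $r\leq2r_0$ we have $E=\cJ W_1+o(\eps)\rho^{1/2}$.
\end{Lem}

\begin{proof}
On the neck $z=O(\eps)$. Also $\partial_zg_z=O(h^2)$ at $z=0$, and $\eps\rho=o(1)$.

On $|s|\leq3$ the rescaled metric is Euclidean up to $O(\tau^2+h^2\eps+\eps^2)=o(\eps)$. There $W=W_1+\eps w+o(\eps)=O(\eps)$ and $L\tilde\varphi_\pm=O(\eps)$. The claim follows in this region.

Now let $|s|\geq2$ and drop the subscript $\pm$. Call a term {\it negligible} if $\tau\rho^2$ times it is $o(\eps)\rho^{1/2}$. We have
$$U=O(\eps),\qquad DU=O(\rho^{-1}),\qquad D^2U=O(\rho^{-1}r^{-1}).$$
Write $P$ for $DU$. The area integrand is the sum of three parts. The first is its quadratic Taylor polynomial in $(z,P)$. The second is $\sqrt{1+|P|^2}-1-|P|^2/2$. The third consists of terms of the types $z^3$, $h^2zP^2$, $z^2P^2$ and $x^2P^4$, with smooth bounded coefficients. So, with $\cM_E$ and $\Delta$ the Euclidean operators,
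$$\cM(U)=LU+\cM_E(U)-\Delta U+O\big(\eps^2+h\rho^{-2}+h\eps\rho^{-1}r^{-1}+r\rho^{-3}\big).$$
Multiplied by $\tau\rho^2$, the error is $O(\tau\eps^2\rho^2+h\tau+h\eps+\tau^2)$. It is negligible because $\tau\eps\rho^{3/2}\leq\eps\tau^{-1/2}=o(1)$.

Next, $L-\Delta=O(r^2)D^2+O(r)D+O(1)$. By \eqref{e:omega},
$$\tau\rho^2(L-\Delta)\omega=O(\tau^2+r^2\eps\rho^{1/2}),$$
so $(L-\Delta)\omega$ is negligible. Since $\Delta\tilde\varphi=\Delta R$, we conclude that up to negligible terms
$$\cM(U)-L\tilde\varphi=\cM_E(U)-\Delta R .$$

Finally write $U=m+\tau s+\phi$, so that $D\phi=O(\eps)$. Let $\cM_E'$ be the linearization of $\cM_E$ at the catenoid $m+\tau s$. Then
$$\cM_E(U)=\cM_E'\phi+O(\eps^2/r),\qquad(\cM_E'-\Delta)R=O(\rho^{-2}\eps r^{-1/2}).$$
Multiplied by $\tau\rho^2$, these errors are $O(\eps^2\rho)$ and $O(\eps\tau^{1/2})$, so they are negligible. What remains is $\pm\tau\rho^2\cM_E'(\phi-R)=\cJ(W_1+\eps w)$.
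\end{proof}

Let $\chi$ be a cutoff function equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and put $\chi_a=\chi(r/r_0)$. For $|s|\geq2$ we have $\cJ W_1=2\rho^{-2}W_1$. So $|\cJ W_1|\leq C_0\eps/\rho$ everywhere, and Lemma \ref{l:error} gives
\begin{equation}\label{e:Ebound}
\|\chi_aE\|_0\leq C_0\eps .
\end{equation}
Since $\cJ(e/\rho)=0$, integration by parts gives $\int\rho^{-1}e\,\cJ W_1\,ds\,d\vartheta=2\pi(b_+-b_-)$. By Lemma \ref{l:error} and \eqref{e:db}, the {\it force} on the neck is therefore
\begin{equation}\label{e:force}
F_a:=\int\chi_aE\,\rho^{-1}e\,ds\,d\vartheta=2\pi\nabla\Phi_{j-1}(p_a)+o(\eps).
\end{equation}

\medskip
{\sc The fixed point.} For each sheet $j$, summing over the necks attached to it, put
$$U_j=\varphi_j+\sum_a\chi_a\,\omega_{a,\pm},\qquad\tilde\chi_j=1-\sum_a\chi(2r/r_0).$$
Here $\pm$ is $+$ for necks below the sheet and $-$ for necks above it. Let $\cM_0=\cM^\sharp$, let $\cM_j=\cM$ for $j\geq1$, and set
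$$f_j=\tilde\chi_j\,\big(\cM_j(U_j)-\eps_jLv_j\big).$$
We claim that
\begin{equation}\label{e:outer}
\|f_j\|_{C^{0,1/2}(\Sigma)}\leq\eps_j^{6/5}.
\end{equation}
Indeed, for the necks attached to sheet $j$, both $\tau$ and $\eps$ are $\eps_j^{1+o(1)}$. On the support of $\tilde\chi_j$ we have $r\geq r_0/2=\eps_j^{1/10+o(1)}$. There, in the unscaled $C^{2,1/2}$ norm, $U_j$ is at most $\eps_j^{3/4-o(1)}$, and by \eqref{e:omega} $\chi_a\omega_{a,\pm}$ is at most $\eps_j^{13/10-o(1)}$. For $j\geq1$,
$$\cM(U_j)-\eps_jLv_j=\big(\cM(U_j)-LU_j\big)+L\sum_a\chi_a\omega_{a,\pm},$$
and the first term is quadratic in $U_j$. For $j=0$ there is a further error $O(h^2)$, by \eqref{e:sharp} and $L\Phi_0=-h\psi$. The factor $\tilde\chi_j$ costs at most $\eps_j^{-1/20-o(1)}$. This proves \eqref{e:outer}.

Identify each $B_i$ with the closed unit disk, and let $\Pi$ be the nearest point projection onto it. Regard $F_a\in T_{p_a}\Sigma$ as a vector in this chart. Fix a bump function $\zeta(s)$ with $\pi\int\zeta/\rho\,ds=1$. Define new values of the unknowns by
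\begin{align*}
\theta_a'&=\theta_a\,\frac{d_+-d_-}{2\tau\log(2/\tau)},&p_a'&=\Pi(p_a-F_a/\eps),\\
\eps\cJ w_a'&=-\chi_aE+\zeta\,F_a\cdot e,&\eps_jLv_j'&=-f_j .
\end{align*}
The right side of the equation for $w_a'$ is orthogonal to $e/\rho$, and we solve it by Lemma \ref{l:cat}.

By \eqref{e:db}, $\theta_a'=\Phi_{j-1}(p_a)/(2\eps)+o(1)$. By \eqref{e:Ebound}, $\|w_a'\|_2\leq C_0$. By \eqref{e:outer}, $\|v_j'\|_{C^{2,1/2}}\leq C\eps_j^{1/5}$. Hence, for $\Gamma$ large and then $h$ small, this map preserves the set \eqref{e:unknowns}.

Give the $v_j$ the $C^2$ topology and the $w_a$ the $C^2_{\rm loc}$ topology. Then \eqref{e:unknowns} is compact and convex. The map is continuous: for fixed $h$ and $N$, the right sides have uniformly compact support and vary continuously in $C^0$, so the solutions vary continuously in $C^0_{\rm loc}$, and they are bounded in $C^{2,1/2}_{\rm loc}$. By the Schauder--Tychonoff theorem there is a fixed point.

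\begin{proof}[Proof of Proposition \ref{p:stack}]
Consider such a fixed point. The equation $\theta_a'=\theta_a$ is \eqref{e:match}. So $\tilde\varphi_\pm=\varphi_\pm$, and the necks and the graphs of the $U_j$ agree where $|s|\geq2$ and $r\leq r_0$. They form a closed connected surface $\Sigma_N$ of genus $\sum(|S_j|-1)$.

{\it Minimality.} The equation $p_a'=p_a$ says that either $F_a=0$, or $p_a\in\partial B_i$ and $F_a$ points strictly inward. The second case is excluded by \eqref{e:force} and \eqref{e:out}. So $F_a=0$, and the equation for $w_a$ gives
$$\cH=\pm\eta\,\tau\rho^2L\varphi_\pm\qquad\text{for }r\leq r_0 .$$
For each sheet $j$ attached to this neck, it follows that $\cM_j(U_j)=\eps_jLv_j$ for $r_0/2\leq r\leq r_0$. Hence $f_j=0$, and so $Lv_j=0$, on all of $r\leq r_0$. Thus $L\varphi_\pm=0$ and $\cH=0$ there. Outside these disks $\tilde\chi_j=1$, and the equation for $v_j$ reads $\cM_j(U_j)=0$.

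Outside the $D_i$ we have $U_0=h(u_0+o(1))>2h$, and $U_j=o(h)$ for $j\geq1$. By \eqref{e:agree}, $\Sigma_N$ is minimal for $g$. It is smooth by elliptic regularity.

{\it Embeddedness.} Outside the $D_i$, and over any $D_i$ in which sheet $j$ has no neck, $U_j$ is comparable to $\eps_j$. Over the disk containing a neck $(j,i)$, the sheets $j-1$ and $j$ form an annulus, at heights between $\eps_j/C$ and $C\eps_{j-1}$. Since $\eps_{j+1}=o(\eps_j)$, different pieces do not meet. It remains to see that each annulus is embedded.

After rescaling, its part $|s|\leq3$ is $C^2$-close to the catenoid, so we need only check that $U_{j-1}>U_j$ for $|s|\geq2$. For $r\leq r_0$ the difference is $2\tau|s|+o(\tau)>0$. Fix a small $r_1>0$. For $r_0\leq r\leq r_1$ the difference is
$$2\tau\log(2r/\tau)+O(\eps r)+o(\tau)\geq\tau|\log\tau|-C\eps r_1>0 .$$
For $r\geq r_1$, $U_{j-1}$ is comparable to $\eps_{j-1}$ while $U_j=O(\eps_j)$. So $\Sigma_N$ is embedded. It is orientable, since it lies in $\Sph^2\times\RR$.

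{\it Index.} The piece $|s|\leq3$ of the catenoid is unstable, because the Jacobi field $s\tanh s-1$ has two zeros in $(-3,3)$. For small $h$ the corresponding piece of every neck is therefore unstable. These pieces are disjoint, so the index of $\Sigma_N$ is at least $N$.

Since $h$ does not depend on $N$ or on the $S_j$, we conclude that $g_h\in\cV$.
\end{proof}

\appendix

\section{Generic perturbations supported in an open set}

The next lemma is a local form of the bumpy metric theorem \cite{Ab}, \cite{An} and of the Kupka--Smale theorem in \cite{CH2}. Iterates are treated as in \cite{Wh}.

\begin{Lem}\label{l:local}
Let $O\subset(M^2,g_1)$ be open and let $X$ be the closure of $C_c^\infty(O)$ in $C^\infty(M)$. For a residual set of $\phi\in X$, the following hold in the metric $e^{2\phi}g_1$.

(1) Every closed geodesic meeting $O$, and each of its iterates, is nondegenerate.

(2) If a noncompact simple geodesic meets $O$ and is asymptotic at both ends to hyperbolic closed geodesics, then it has no nonzero bounded Jacobi field.
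\end{Lem}

\begin{proof}
Consider a pair $(\phi,\gamma)$, where $\gamma$ is either a primitive closed geodesic meeting $O$ or a geodesic as in (2). In a two-dimensional section of the geodesic flow, the nearby geodesics of the same kind are zeros of a smooth map $\Psi(\phi',\cdot):B\to\RR^2$. Here $B$ is a small closed disk and $\phi'$ is near $\phi$. In the first case $\Psi$ is the return map minus the identity. In the second it is the difference of parameterizations of compact arcs of the stable and unstable manifolds of the ends. A zero is degenerate exactly when the geodesic has a nonzero periodic, respectively bounded, Jacobi field.

The Wronskian identifies these Jacobi fields $J$ with the dual of the cokernel of the derivative of $\Psi(\phi,\cdot)$. Choose a short arc of $\gamma$ in $O$ with a neighborhood that meets no other part of the closure of $\gamma$. If $\dot\phi$ is supported in this neighborhood, the variation of $\gamma$ solves $Lu=\partial_\nn\dot\phi$. So the variation of $\Psi$ pairs with $J$ to give $\pm\int J\,\partial_\nn\dot\phi$. A nonzero $J$ does not vanish on the arc. Hence there are $\phi_1,\phi_2\in C_c^\infty(O)$ for which
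$$(t_1,t_2,v)\mapsto\Psi(\phi'+t_1\phi_1+t_2\phi_2,v)$$
is a submersion, for $\phi'$ near $\phi$ and small $t_1,t_2$, after shrinking $B$. By Sard's theorem, the relatively closed set of nearby $\phi'$ for which $\Psi(\phi',\cdot)$ has a degenerate zero in $B$ is nowhere dense. Since $X$ and the unit tangent bundle are second countable, countably many such neighborhoods account for all pairs. This proves (2), and proves (1) for primitive geodesics.

A nondegenerate primitive $\gamma$ meeting $O$ continues uniquely for $\phi'$ near $\phi$. For each $m$, the set of nearby $\phi'$ for which its $m$-th iterate is degenerate is relatively closed. It is also nowhere dense. Indeed, Lemma \ref{l:conf}(2), applied on a short arc in $O$ with a small bump function $b\geq0$, keeps the geodesic and strictly lowers every eigenvalue of $-L$ on the iterate. Countably many such neighborhoods again suffice.
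\end{proof}

\section{The Jacobi operator of the catenoid}

The following is standard; cf.\ \cite{MaPaPo}. The notation is that of Section \ref{s:open}.

\begin{Lem}\label{l:cat}
If $\|f\|_0<\infty$ and $\int f\rho^{-1}e\,ds\,d\vartheta=0$, then $\cJ w=f$ has a solution, linear in $f$, with
$$\|w\|_2\leq C_0\|f\|_0,\qquad\sup\rho^{-1/2}|w|\leq C_0\sup\rho^{-1/2}|f| .$$
\end{Lem}

\begin{proof}
Assume that $|f|\leq\rho^{1/2}$ and split $f$ into Fourier modes in $\vartheta$. In mode $0$, solve the ordinary differential equation with $w(0)=w'(0)=0$. The homogeneous solutions are $\tanh s$ and $s\tanh s-1$, so
$$|w(s)|\leq C_0\Big|\int_0^s(1+|s-t|)\,\rho(t)^{1/2}dt\Big|\leq C_0\rho^{1/2}.$$
In modes $\pm1$ take
$$w(s)=\frac1{\rho(s)}\int_0^s\rho(t)^2\int_{-\infty}^t\frac{f(t')}{\rho(t')}\,dt'\,dt .$$
By the orthogonality assumption the inner integral is $O(\rho(t)^{-1/2})$, so $w=O(\rho^{1/2})$.

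On the span of the remaining modes, $-\partial_\vartheta^2-2\rho^{-2}\geq2$. Solve the Dirichlet problem on $|s|\leq T$. The function $y(s)=\|w(s,\cdot)\|_{L^2(\Sph^1)}$ satisfies $y''\geq2y-C_0\rho^{1/2}$ where it is positive. The maximum principle gives $y\leq C_0\cosh(s/2)$. Let $T\to\infty$. The limit is unique among solutions with this growth, so it is linear in $f$. Interior elliptic estimates now give both bounds.
\end{proof}

\begin{thebibliography}{HaNoRu}

\bibitem[Ab]{Ab} R. Abraham, Bumpy metrics, {\it Global Analysis}, Proc. Sympos. Pure Math. 14 (1970), 1--3.

\bibitem[An]{An} D.V. Anosov, On generic properties of closed geodesics, {\it Izv. Akad. Nauk SSSR Ser. Mat.} 46 (1982), 675--709.

\bibitem[CB]{CB} A. Casson and S. Bleiler, {\it Automorphisms of surfaces after Nielsen and Thurston}, Cambridge Univ. Press, 1988.

\bibitem[CD]{CD} T.H. Colding and C. De Lellis, Singular limit laminations, Morse index, and positive scalar curvature, {\it Topology} 44 (2005), 25--45.

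\bibitem[CH1]{CH1} T.H. Colding and N. Hingston, Metrics without Morse index bounds, arXiv:math/0210290.

\bibitem[CH2]{CH2} T.H. Colding and N. Hingston, Geodesic laminations with closed ends on surfaces and Morse index; Kupka--Smale metrics, arXiv:math/0208133.

\bibitem[dPKW]{dPKW} M. del Pino, M. Kowalczyk and J. Wei, On De Giorgi's conjecture in dimension $N\geq9$, {\it Ann. of Math.} 174 (2011), 1485--1569.

\bibitem[FLP]{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, {\it Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem[GrLa]{GrLa} M. Gromov and H.B. Lawson, The classification of simply connected manifolds of positive scalar curvature, {\it Ann. of Math.} 111 (1980), 423--434.

\bibitem[HaNoRu]{HaNoRu} J. Hass, P. Norbury and J.H. Rubinstein, Minimal spheres of arbitrarily high Morse index, {\it Comm. Anal. Geom.} 11 (2003), 425--439.

\bibitem[KaMc]{KaMc} N. Kapouleas and P. McGrath, Generalizing the linearized doubling approach, I, {\it Camb. J. Math.} 11 (2023), 299--439.

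\bibitem[MaPaPo]{MaPaPo} R. Mazzeo, F. Pacard and D. Pollack, Connected sums of constant mean curvature surfaces in Euclidean 3 space, {\it J. Reine Angew. Math.} 536 (2001), 115--165.

\bibitem[Mo]{Mo} J. Moser, A stability theorem for minimal foliations on a torus, {\it Ergodic Theory Dynam. Systems} 8$^*$ (1988), 251--281.

\bibitem[PiRu]{PiRu} J. Pitts and J.H. Rubinstein, Applications of minimax to minimal surfaces and the topology of 3-manifolds, {\it Proc. Centre Math. Anal. Austral. Nat. Univ.} 12 (1987), 137--170.

\bibitem[QY]{QY} H. Qiu and J. Yin, A residual counterexample to the finite genus finite index conjecture on ${\bf RP}^3$, arXiv:2612.16193.

\bibitem[Wh]{Wh} B. White, On the bumpy metrics theorem for minimal submanifolds, {\it Amer. J. Math.} 139 (2017), 1149--1155.

\end{thebibliography}

\end{document}
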